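\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\dz}{\langle}{\rangle}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\IF}{\mathrm{IF}^*}
\newcommand{\conc}{{}^{\frown}}

\title{Diffeomorphism Groups with Non-Borel Conjugacy Relation}
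\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two diffeomorphisms of a manifold are \emph{$C^r$-conjugate} if they differ by a change of coordinates of class $C^r$. We prove that the conjugacy relation of $\Diff^r(M)$ is complete analytic, hence not Borel, for every compact connected manifold $M$ of positive dimension and every finite $r\ge1$, and also for $r=\infty$ if $M$ has dimension at least $2$. The same holds for the equivalence of compact subsets of the interval under $C^1$ diffeomorphisms. The results on the interval answer two questions of Hevessy and Vejnar. The complexity is already present inside a single topological conjugacy class. The proofs translate trees into systems of linear equations modulo $2$, and then into geometric configurations in which each violated equation is paid for by an oscillation of a derivative.
\end{abstract}

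\maketitle

\section{Introduction}

Given a compact connected smooth manifold $M$, possibly with boundary, and $r\in\{1,2,\dots,\infty\}$, let $\Diff^r(M)$ be the Polish group of its $C^r$ diffeomorphisms. This group acts on itself by conjugation, and on the space $K(M)$ of compact subsets of $M$ by taking images. To describe the orbits of these actions is to classify dynamical systems, or compact sets, up to a differentiable change of coordinates.

A minimal requirement for such a classification to be effective is that the set of pairs of equivalent objects be Borel. That set is always analytic. If it is \emph{complete analytic}, then it is not Borel, and deciding whether two objects are equivalent is as hard as deciding whether a tree on $\N$ has an infinite branch.

Several conjugacy problems are known to be of this kind. Foreman, Rudolph and Weiss proved it for isomorphism of ergodic transformations \cite{FRW}, and Foreman and Weiss for measure isomorphism of area-preserving diffeomorphisms of the torus \cite{FW}. For \emph{topological} conjugacy of diffeomorphisms, the relation at the center of Smale's classification program \cite{Sm}, it was proved by Foreman and Gorodetski in dimension at least $5$ \cite{FG}. For homeomorphisms of the interval it follows from work of Hjorth \cite{Hj}.

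Hevessy and Vejnar \cite{HV} recently studied the conjugation and hyperspace actions of groups of more regular homeomorphisms. They showed that the absolutely continuous ones induce complete analytic relations, and asked whether the two relations induced by the diffeomorphisms of the interval are Borel \cite[Questions 1 and 2]{HV}. We answer both questions in the negative.

\begin{theorem}\label{thm:interval}
The conjugacy relation of $\Diff^1([0,1])$ and the orbit equivalence relation of $\Diff^1([0,1])\curvearrowright K([0,1])$ are complete analytic.
\end{theorem}

This is a special case of our main result, which covers all dimensions and higher regularities.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected smooth manifold of dimension $d\ge1$, and let $r\in\{1,2,\dots,\infty\}$.
\begin{enumerate}
\item\label{itm:conj} If $d\ge2$, or if $r<\infty$, then the conjugacy relation of $\Diff^r(M)$ is complete analytic.
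\item\label{itm:sets} If $d\ge2$, or if $M=[0,1]$ and $r=1$, then the orbit equivalence relation of $\Diff^r(M)\curvearrowright K(M)$ is complete analytic.
\end{enumerate}
\end{theorem}

The proofs apply unchanged to orientation preserving diffeomorphisms, and to the conjugation action of $\Diff^r(M)$ on all homeomorphisms of $M$.

Let us explain how the differentiable setting differs from the topological one. A homeomorphism can rearrange infinitely many small pieces of $M$ with great freedom, whereas a diffeomorphism is almost affine at small scales. In fact, if $r$ is finite and we require the $r$-th derivatives of the conjugating map to be H\"older, then conjugacy becomes an $F_\sigma$ relation, by the Arzel\`a--Ascoli theorem. For finite $r$, all the complexity in Theorem~\ref{thm:main} must therefore be stored in the modulus of continuity of the $r$-th derivative.

We first isolate a combinatorial problem of exactly this shape. To a tree we associate a sequence of linear equations modulo $2$, each carrying a rank. We allow a solution to violate some equations, as long as their ranks tend to infinity, \emph{however slowly}. We then build two geometric objects together with a compact family of possible matchings between them. Each equation is assigned a small region of $M$. A matching which violates the equation must oscillate there, by an amount which decreases with the rank.

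The ingredients have precedents. Replacing a tree by a system of cosets is an idea found in the work of Makkai \cite{Ma} and Solecki \cite{So}. Our diffeomorphisms of the interval are time-one maps of flows which are regular only at special times. They are modeled on the examples of Sergeraert \cite{Se} and Eynard \cite{Ey}, which are related to the Anosov--Katok method \cite{AK}. The nested intervals and balls that we use are in the spirit of constructions of Pixton \cite{Pi} and of Bowen and Franks \cite{BF}.

Topological conjugacy does not distinguish the diffeomorphisms that we construct, so the proof gives the following.

\begin{corollary}\label{cor:one-class}
Under the hypotheses of Theorem~\ref{thm:main}.\eqref{itm:conj}, there is a compact subset of $\Diff^r(M)$, all of whose elements are topologically conjugate to one another, on which $C^r$-conjugacy is complete analytic.
\end{corollary}

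Our methods do not reach the remaining one-dimensional cases. In particular, we do not know the answer to the following.

\begin{question}
Is the conjugacy relation of $\Diff^\infty([0,1])$ Borel? For $r\ge2$, is the orbit equivalence relation of $\Diff^r([0,1])\curvearrowright K([0,1])$ Borel?
\end{question}

\subsection{Plan of the paper}
Section~\ref{sec:tests} contains the combinatorial reduction. The three sections after it are independent of one another. Section~\ref{sec:dim1} treats conjugacy in dimension $1$, Section~\ref{sec:sets} compact subsets of the interval, and Section~\ref{sec:high} both problems in dimension at least $2$. Theorem~\ref{thm:main} and Corollary~\ref{cor:one-class} follow by combining Fact~\ref{fact:IF} with Theorems~\ref{thm:dim1}, \ref{thm:sets} and~\ref{thm:high}.

\section{Trees and Parity Tests}\label{sec:tests}

In this section we fix notation and describe the problem that will be reduced to conjugacy. Our reference for descriptive set theory is \cite{Ke}.

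For a smooth map $u$ on a subset of $\R^d$, let $\norm{u}_k$ be the largest of the supremum norms of its derivatives of order $0,\dots,k$. For $z\in\R$, let $\dz{z}$ be the distance from $z$ to $\Z$. We will repeatedly use that a series $\sum_n u_n$ of smooth maps with pairwise disjoint supports converges in the $C^k$ norm as soon as $\norm{u_n}_k\to0$.

An analytic set is \emph{complete analytic} if every analytic subset of a zero-dimensional Polish space is its preimage under a continuous map. Let $\Tr$ be the compact space of nonempty subtrees of $2^{<\N}$. Let $\IF\subseteq\Tr$ be the set of trees which have a branch with infinitely many ones.

\begin{fact}[{\cite[\S27.A]{Ke}}]\label{fact:IF}
The set $\IF$ is complete analytic.
\end{fact}

Indeed, a nonempty tree $S$ on $\N$ is ill-founded if and only if the initial segments of the words $0^{s_0}1\cdots0^{s_{k-1}}10^j$, for $(s_0,\dots,s_{k-1})\in S$ and $j\in\N$, form a tree in $\IF$.

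The relations in Theorem~\ref{thm:main} are analytic, being induced by continuous actions of Polish groups. It is thus enough to reduce $\IF$ continuously to each of them.

\begin{definition}
A \emph{test} is a triple $(F,c,m)$, where $F\subseteq\N$ is finite, $c\in\{0,1\}$ and $m\in\N$. We call $m$ its \emph{rank}. A sequence $x\in\{0,1\}^\N$ \emph{passes} the test if $\sum_{i\in F}x_i\equiv c\pmod2$, and \emph{fails} it otherwise. The \emph{empty test} is $(\emptyset,0,0)$.

We say that $x$ is a \emph{solution} of a sequence of tests $(F_n,c_n,m_n)_{n\in\N}$ if, for every $m$, there are only finitely many $n$ such that $m_n=m$ and $x$ fails the $n$-th test.
\end{definition}

\begin{lemma}[From Trees to Tests]\label{lem:tests}
One can assign to each $T\in\Tr$ a sequence of tests $(F_n,c_n,m_n)_{n\in\N}$ so that:
\begin{enumerate}
\item for each $n$, the $n$-th test is a locally constant function of $T$;
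\item $F_n\subseteq\{0,\dots,n-1\}$ and $\abs{F_n}\le3$, with $F_n=\emptyset$ only for the empty test;
\item each $i\in\N$ belongs to finitely many of the sets $F_n$;
\item the sequence has a solution if and only if $T\in\IF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\N$ with the set of pairs $(u,j)$, where $j\in\N$ and $u$ is a binary word of length $\abs{u}\le j$. The \emph{$j$-th batch} consists of the following tests, written as equations modulo $2$:
\begin{enumerate}[label=(\alph*)]
\item $x_{\emptyset,j}=1$;
\item $x_{u,j}+x_{u0,j}+x_{u1,j}=0$, for $\abs{u}<j$;
\item $x_{u,j}+x_{u,j+1}=0$, for $\abs{u}=j$;
\item for $\abs{u}=j$, the test $x_{u,j}=0$ if $u\notin T$, and the empty test if $u\in T$;
\item $x_{u,j}=0$, for $\abs{u}=j$.
\end{enumerate}
The tests (a)--(d) have rank $0$, and the rank of (e) is the number of ones in $u$. List the batches one after the other, inserting empty tests at positions independent of $T$ to ensure that $F_n\subseteq\{0,\dots,n-1\}$. The first three conditions are then clear.

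Suppose that $b$ is a branch of $T$ with infinitely many ones. Put $x_{u,j}=1$ exactly when $u$ is an initial segment of $b$. The only tests that $x$ fails are those of type (e) for the initial segments of $b$. Their ranks tend to infinity, so $x$ is a solution.

Conversely, let $x$ be a solution. There is $J$ such that $x$ passes (a)--(d) in all batches $j\ge J$. By (a) and (b), there is a word $u_J$ of length $J$ with $x_{u_J,J}=1$. If $j\ge J$ and $u_j$ is a word of length $j$ with $x_{u_j,j}=1$, then (c) and (b) give an extension $u_{j+1}$ of $u_j$ by one letter with $x_{u_{j+1},j+1}=1$. By (d), all the words $u_j$ belong to $T$. Since $x$ fails (e) for each of them, the number of ones in $u_j$ tends to infinity. Hence $T\in\IF$.
\end{proof}

We refer to this sequence as \emph{the tests of $T$}. In Section~\ref{sec:dim1} the possible matchings will be parametrized by a real number, so we also need the following version.

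\begin{lemma}[From Tests to Phases]\label{lem:phases}
One can assign to each $T\in\Tr$ integers $q_n\ge1$ and numbers $\alpha_n,w_n\in[0,1]$, each a locally constant function of $T$, so that
\begin{equation*}
T\in\IF\iff\text{there is }t\in[0,1]\text{ such that }w_n\dz{q_nt-\alpha_n}\to0.
\end{equation*}
\end{lemma}

\begin{proof}
Let $Q_i\coloneqq2^{i^2}$. Using the tests of $T$, set
\begin{equation*}
(q_{2n},\alpha_{2n},w_{2n})\coloneqq(2Q_n,0,1),\qquad
(q_{2n+1},\alpha_{2n+1},w_{2n+1})\coloneqq\Bigl(\sum_{i\in F_n}Q_i,\ \frac{c_n}{2},\ 2^{-m_n}\Bigr),
\end{equation*}
except that the second triple is $(1,0,0)$ if the $n$-th test is empty.

Say that $t$ \emph{codes} $x\in\{0,1\}^\N$ if $\dz{Q_it-x_i/2}\to0$. Every $x$ is coded by $t=\sum_lx_l/(2Q_l)\in[0,1]$: in $Q_it$, the terms with $l<i$ are integers, and those with $l>i$ add up to at most $2^{-2i-1}$. Moreover, $t$ codes some sequence if and only if $w_n\dz{q_nt-\alpha_n}\to0$ along the even indices.

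Suppose that $t$ codes $x$. Along the nonempty tests we have $\abs{F_n}\le3$ and $\min F_n\to\infty$. Therefore $\dz{q_{2n+1}t-\alpha_{2n+1}}$ tends to $0$ along the nonempty tests that $x$ passes, and to $1/2$ along those that it fails. So $w_n\dz{q_nt-\alpha_n}\to0$ along the odd indices if and only if $x$ is a solution. We conclude by Lemma~\ref{lem:tests}.
\end{proof}

\section{Conjugacy in Dimension One}\label{sec:dim1}

Throughout this section $r\ge1$ is finite. We conjugate a very slow flow by maps which carry a wave on each of infinitely many intervals. The time-one map shifts each wave by a whole number of periods, and is therefore hardly affected.

\subsection{A flow with waves}
Choose disjoint compact intervals $I_0,I_1,\dots\subseteq(1/2,1)$ which converge monotonically to $1$, and let $J_n$ be the middle third of $I_n$. Let $\beta_n\colon\R\to[0,1]$ be smooth, supported in $J_n$, and equal to $1$ on the middle third of $J_n$. Let $\chi,\chi_0,\chi_1,\dots$ be a locally finite smooth partition of unity on $[0,1)$ by compactly supported functions, with $\chi=1$ near $0$ and $\chi_n=1$ on $I_n$. Pick $v_n>0$ so small that
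\begin{equation}\label{eq:v}
9v_n\le\abs{J_n},\qquad v_n\norm{\beta_n}_{r+1}\le2^{-n},\qquad v_n\norm{\chi_n}_n\le2^{-n}.
\end{equation}
The vector field $\xi(y)\coloneqq y\chi(y)+\sum_nv_n\chi_n(y)$ is smooth on $[0,1]$, positive on $(0,1)$, and flat at $1$. It equals $y$ near $0$ and $v_n$ on $I_n$. Let $(\varphi^t)$ be its flow. Each $\varphi^t$ is infinitely tangent to the identity at $1$.

Given integers $q_n\ge1$ and weights $w_n\in[0,1]$, put
\begin{equation*}
\omega_n\coloneqq2\pi q_n/v_n,\qquad A_n\coloneqq2^{-r-1}w_n\omega_n^{-r}.
\end{equation*}
By \eqref{eq:v}, $\omega_n\ge\norm{\beta_n}_{r+1}\ge1$. The Leibniz rule shows that, for every $\vartheta\in\R$,
\begin{equation}\label{eq:leibniz}
\text{if }\abs{\gamma^{(j)}}\le c\,\omega_n^j\text{ for all }j\le r,\text{ then }\norm{A_n\gamma(y)\sin(\omega_ny+\vartheta)}_r\le c\,w_n/2.
\end{equation}
This applies with $c=1$ to $\gamma=\beta_n$. By \eqref{eq:v} and the mean value theorem, it applies with $c=2^{-n}$ to $\gamma(y)=\beta_n(y+tv_n)-\beta_n(y)$, for $t\in[0,1]$.

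For a sequence of reals $\alpha=(\alpha_n)$, define
\begin{equation*}
H_\alpha(y)\coloneqq y+\sum_nA_n\beta_n(y)\sin(\omega_ny-2\pi\alpha_n).
\end{equation*}
By \eqref{eq:leibniz}, $\norm{H_\alpha-\id}_r\le1/2$ on $[0,1)$. Thus $H_\alpha$ is a homeomorphism of $[0,1]$ which is the identity outside $\bigcup_nJ_n$, and a smooth diffeomorphism of $[0,1)$. On $[0,1)$, the derivatives of $H_\alpha^{\pm1}$ of order at most $r$ are bounded in terms of $r$ alone. By the chain rule there is a constant $C$, depending only on $r$, such that
\begin{equation}\label{eq:composition}
C^{-1}\norm{E}_r\le\norm{E\circ H_\alpha^{-1}}_r\le C\norm{E}_r
\end{equation}
for every smooth $E$ with compact support in $[0,1)$.

\begin{lemma}[Matching Waves]\label{lem:waves}
Let $\alpha,\alpha'$ be sequences of reals and $t\in[0,1]$. Set $\theta_n\coloneqq q_nt+\alpha_n-\alpha'_n$. Then $h\coloneqq H_{\alpha'}\varphi^tH_\alpha^{-1}$ belongs to $\Diff^r([0,1])$ if and only if $w_n\dz{\theta_n}\to0$. In that case, $h$ is tangent to the identity to order $r$ at $1$.
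\end{lemma}

\begin{proof}
Let $J'_n$ be the closed $v_n$-neighborhood of $J_n$. On $J_n'$ the map $\varphi^t$ is the translation by $tv_n$, and outside $\bigcup_nJ'_n$ we have $h=\varphi^t$. For $y\in J'_n$, we have $h(H_\alpha(y))=H_{\alpha'}(y+tv_n)=H_\alpha(y)+tv_n+E_n(y)$, where, writing $z=\omega_ny-2\pi\alpha_n$,
\begin{align*}
E_n(y)&\coloneqq A_n\beta_n(y+tv_n)\sin(z+2\pi\theta_n)-A_n\beta_n(y)\sin z\\
&=A_n\bigl(\beta_n(y+tv_n)-\beta_n(y)\bigr)\sin(z+2\pi\theta_n)+2A_n\sin(\pi\theta_n)\beta_n(y)\cos(z+\pi\theta_n).
\end{align*}
The function $E_n$ is supported in $J'_n$, which is preserved by $H_\alpha$. Hence
\begin{equation}\label{eq:series}
h=\varphi^t+\sum_nE_n\circ H_\alpha^{-1},
\end{equation}
and the summands have disjoint supports. Moreover,
\begin{equation}\label{eq:two-sided}
2^{-r}w_n\abs{\sin(\pi\theta_n)}\le\norm{E_n}_r\le2^{-n}+w_n\abs{\sin(\pi\theta_n)}.
\end{equation}
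The upper bound follows from \eqref{eq:leibniz}. For the lower bound, by \eqref{eq:v} there is an interval of length $v_n$ on which $\beta_n(y)=\beta_n(y+tv_n)=1$. There $E_n$ is a sinusoid of amplitude $2A_n\abs{\sin(\pi\theta_n)}$ and period $v_n/q_n\le v_n$, and it suffices to take its $r$-th derivative. Note also that $2\dz{\theta}\le\abs{\sin(\pi\theta)}\le\pi\dz{\theta}$.

If $w_n\dz{\theta_n}\to0$, then the series \eqref{eq:series} converges in $C^r([0,1])$, by \eqref{eq:composition} and \eqref{eq:two-sided}. So $h$ is $C^r$ and tangent to the identity to order $r$ at $1$. Its derivative is positive everywhere, so it is a diffeomorphism.

Conversely, suppose that $h$ is $C^r$ on $[0,1]$. The function $h-\varphi^t$ vanishes on intervals which accumulate at $1$, so its derivatives of order at most $r$ tend to $0$ at $1$. Thus $\norm{E_n\circ H_\alpha^{-1}}_r\to0$, and \eqref{eq:composition} and \eqref{eq:two-sided} give $w_n\dz{\theta_n}\to0$.
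\end{proof}

\subsection{The reduction}

\begin{theorem}\label{thm:dim1}
Let $M$ have dimension $1$ and let $r\ge1$ be finite. There is a continuous map $T\mapsto(f_T,g_T)$ from $\Tr$ to $\Diff^r(M)^2$ such that $f_T$ and $g_T$ are conjugate in $\Diff^r(M)$ if and only if $T\in\IF$. All the maps $f_T,g_T$ lie in one topological conjugacy class.
\end{theorem}

\begin{proof}
Given $T$, take $q_n,\alpha_n,w_n$ from Lemma~\ref{lem:phases}. Writing $0$ for the zero sequence, let
\begin{equation*}
f\coloneqq H_0\varphi^1H_0^{-1},\qquad g\coloneqq H_\alpha\varphi^1H_\alpha^{-1},\qquad h_t\coloneqq H_\alpha\varphi^tH_0^{-1}\quad(t\in[0,1]),
\end{equation*}
so that $h_tf=gh_t$. For $f$ and $g$, the numbers $\theta_n$ of Lemma~\ref{lem:waves} are integers, hence $f,g\in\Diff^r([0,1])$. The $n$-th term of the corresponding series \eqref{eq:series} is locally constant in $T$ and has $C^r$ norm at most $C2^{-n}$. So $f$ and $g$ depend continuously on $T$.

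Embed $[-1,1]$ smoothly in the interior of $M$. Given an increasing homeomorphism of $[0,1]$, its \emph{extension} is the homeomorphism of $M$ obtained by extending it as an odd map to $[-1,1]$ and as the identity elsewhere. Let $f_T,g_T$ be the extensions of $f,g$. They are $C^r$ diffeomorphisms, because $f$ and $g$ are linear near $0$ and tangent to the identity to order $r$ at $1$. Both are topologically conjugate to the extension of $\varphi^1$, which does not depend on $T$.

If $T\in\IF$, choose $t$ as in Lemma~\ref{lem:phases}. By Lemma~\ref{lem:waves}, the extension of $h_t$ belongs to $\Diff^r(M)$, and it conjugates $f_T$ to $g_T$.

Conversely, suppose that some element of $\Diff^r(M)$ conjugates $f_T$ to $g_T$. It preserves $(-1,0)\cup(0,1)$, which is the set of points moved by either map. Restricting it, and composing with $y\mapsto-y$ if necessary, we obtain an increasing $h\in\Diff^r([0,1])$ with $hf=gh$. Since $g'(0)=e$, after composing $h$ with a power of $g$ we may assume that $h'(0)=e^t$ with $t\in[0,1]$.

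Near $0$, both $f$ and $g$ are the map $y\mapsto ey$. So for all small $y$ and all $k\in\N$ we have $h(y)=e^kh(e^{-k}y)$, and letting $k\to\infty$ gives $h(y)=e^ty=h_t(y)$. Both $h$ and $h_t$ conjugate $f$ to $g$, and every backward $f$-orbit in $[0,1)$ tends to $0$, so $h=h_t$. Lemma~\ref{lem:waves} now gives $w_n\dz{q_nt-\alpha_n}\to0$, that is, $T\in\IF$.
\end{proof}

\section{Compact Subsets of the Interval}\label{sec:sets}

In this section we work on $[-1,1]$ rather than $[0,1]$. The sets we construct consist of nested chains of intervals, each ordered like $\Z$. A sequence $x$ acts by shifting all the chains of the $n$-th generation by $x_n$.

We will use the following elementary fact. To prove it, take $\gamma'$ to be piecewise linear and constant outside two short segments at the ends of $I$.

\begin{fact}\label{fact:interpolation}
Let $I,I'$ be compact intervals, and suppose that $\abs{I'}/\abs{I}$, $d_0$ and $d_1$ belong to $[e^{-s},e^s]$. There is an increasing $C^1$ diffeomorphism $\gamma\colon I\to I'$ with derivatives $d_0,d_1$ at the two endpoints and such that $\abs{\log\gamma'}\le2s$.
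\end{fact}

\subsection{Nested chains}
For $L\ge1$, let $p_L\colon\R\to(0,1/2)$ be the diffeomorphism
\begin{equation*}
p_L(s)\coloneqq\frac14+\frac1{2\pi}\arctan\frac sL.
\end{equation*}
For $a\in\Z^n$, let $L(a)\coloneqq2^n+\sum_{i<n}\abs{a_i}$. Define embeddings $\iota_a\colon[-1,1]\to[-1,1]$ by $\iota_\emptyset\coloneqq\id$ and
\begin{equation*}
\iota_{a\conc j}(y)\coloneqq\iota_a\bigl(p_{L(a)}(j+y/4)\bigr)\qquad(j\in\Z).
\end{equation*}
We call $I_a\coloneqq\iota_a([-1,1])$ a \emph{cell of level $n$}, and $\iota_a([0,1])$ its \emph{core}. The cells $I_{a\conc j}$ are pairwise disjoint and ordered like $\Z$. They lie in the interval $\iota_a((0,1/2))$ and accumulate at its two endpoints.

\begin{lemma}\label{lem:distortion}
If $a\in\Z^n$, then $\iota_a'\le2^{-n}$ and $\log\iota_a'$ is $2^{-n}$-Lipschitz.
\end{lemma}

\begin{proof}
The derivative of $y\mapsto p_L(j+y/4)$ is $L/(8\pi(L^2+s^2))$, where $s=j+y/4$. It is at most $1/(4L)$, and its logarithm is $1/(4L)$-Lipschitz. Since $L(a)\ge2^n$, the lemma follows by induction from the chain rule.
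\end{proof}

For each $n$, fix a set $\Lambda_n\subseteq[15/16,1]$ of $n+1$ points which contains $1$. Let $T\in\Tr$ have tests $(F_n,c_n,m_n)$. For $a\in\Z^n$ and $\epsilon\in\{0,1\}$, let
\begin{equation*}
\eta(a)\coloneqq\frac{2^{n-m_n}}{8L(a)},\qquad
\mu_\epsilon(a)\coloneqq\frac34+(-1)^{\epsilon c_n+\sum_{i\in F_n}a_i}\,\eta(a)\in\Bigl[\frac58,\frac78\Bigr].
\end{equation*}
Let $R_\epsilon(a)\coloneqq\iota_a(\{\mu_\epsilon(a)\}\cup\Lambda_n)$, and let $K_\epsilon(T)$ be the closure of $\bigcup_aR_\epsilon(a)$.

\begin{lemma}[Reading a Solution]\label{lem:read1}
If some $h\in\Diff^1([-1,1])$ maps $K_0(T)$ onto $K_1(T)$, then the tests of $T$ have a solution.
\end{lemma}

\begin{proof}
The isolated points of $K_\epsilon(T)$ are those of the sets $R_\epsilon(a)$. The largest point of $K_\epsilon(T)$ is isolated and the smallest is not, so $h$ is increasing.

Let $a\in\Z^n$ with $n\ge1$, and let $a^+$ be obtained by adding $1$ to the last entry of $a$. The $n+2$ points of $R_\epsilon(a)$ are consecutive in $K_\epsilon(T)$. They are immediately preceded by $\iota_a(1/2)$ and immediately followed by $\iota_{a^+}(0)$, neither of which is isolated. Hence the sets $R_\epsilon(a)$, for $a\in\Z^n$, are exactly the maximal runs of $n+2$ consecutive isolated points. The core of $I_{a^+}$ stretches from the point which follows $R_\epsilon(a)$ to the end of the next run of the same length. It follows that $h$ maps each core of level $n\ge1$ onto a core of level $n$, and the corresponding run onto the corresponding run.

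The cores of the cells $I_{0^n}$ are nested, so their images are the cores of the cells $I_{b|n}$, for some $b\in\Z^\N$. For $n\ge1$, the map $\Phi_n\coloneqq\iota_{b|n}^{-1}h\,\iota_{0^n}$ is an increasing diffeomorphism of $[0,1]$ which sends $\mu_0(0^n)$ to $\mu_1(b|n)$. By Lemma~\ref{lem:distortion} and the uniform continuity of $\log h'$, the oscillation of $\log\Phi_n'$ tends to $0$. Therefore $\Phi_n\to\id$ uniformly.

Let $x$ be the reduction of $b$ modulo $2$. If $x$ fails the $n$-th test, then $\mu_1(b|n)<3/4$, whereas $\mu_0(0^n)=3/4+2^{-m_n}/8$. For each rank this can happen only finitely often, so $x$ is a solution.
\end{proof}

\begin{lemma}[Realizing a Solution]\label{lem:realize1}
If the tests of $T$ have a solution, then some increasing $h\in\Diff^1([-1,1])$ maps $K_0(T)$ onto $K_1(T)$.
\end{lemma}

\begin{proof}
Let $x$ be a solution. For $a\in\Z^n$, write $\bar a\coloneqq(a_i+x_i)_{i<n}$ and $\delta(a)\coloneqq(n+1)/L(a)\le1$. Let $\zeta(a)\coloneqq\eta(a)$ if $x$ fails the $n$-th test, and $\zeta(a)\coloneqq0$ otherwise. Below, $C$ denotes an absolute constant which may change from line to line.

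We first construct the shift inside one cell. Put $L=L(a)$ and $\bar L=L(\bar a)$, so that $\abs{L-\bar L}\le n$ and $\bar L\ge L/2$. Define $\sigma\colon(0,1/2)\to(0,1/2)$ by $\sigma(p_L(s))\coloneqq p_{\bar L}(s+x_n)$. With $u=s/L$, $\lambda=L/\bar L$ and $\nu=x_n/\bar L$, we have
\begin{equation*}
\sigma'(p_L(s))=\lambda\,\frac{1+u^2}{1+(\lambda u+\nu)^2}.
\end{equation*}
So $\sigma$ extends to a $C^1$ diffeomorphism of $[0,1/2]$, and
\begin{equation*}
\abs{\log\sigma'}\le3\abs{\log\lambda}+\nu\le6\delta(a).
\end{equation*}
Also $\abs{\eta(a)-\eta(\bar a)}\le\delta(a)$. The signs in $\mu_0(a)$ and $\mu_1(\bar a)$ agree exactly when $x$ passes the $n$-th test, hence
\begin{equation*}
\abs{\mu_0(a)-\mu_1(\bar a)}\le\delta(a)+2\zeta(a).
\end{equation*}

Apply Fact~\ref{fact:interpolation} to the intervals $[-1,0]$, $[1/2,\mu_0(a)]$ and $[\mu_0(a),15/16]$. We obtain a $C^1$ diffeomorphism $\gamma_a$ of $[-1,1]$ which extends $\sigma$, sends $\mu_0(a)$ to $\mu_1(\bar a)$, is the identity on $[15/16,1]$, has derivative $1$ at $-1$, and satisfies
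\begin{equation}\label{eq:gamma}
\abs{\log\gamma_a'}+\abs{\gamma_a-\id}\le
\begin{cases}
C\delta(a)&\text{on }[-1,1/2],\\
C(\delta(a)+\zeta(a))&\text{on }[1/2,1].
\end{cases}
\end{equation}
Here the bound on $\gamma_a-\id$ follows from the bound on the derivative, since $\gamma_a$ fixes $1/2$.

We now define increasing $C^1$ diffeomorphisms $h_n$ such that $h_n=\iota_{\bar a}\iota_a^{-1}$ on each cell $I_a$ of level $n$. Let $h_0\coloneqq\id$. Given $h_n$, let $h_{n+1}$ be $\iota_{\bar a}\gamma_a\iota_a^{-1}$ on each cell $I_a$ of level $n$, and $h_n$ elsewhere. By the definition of $\sigma$, the map $h_{n+1}$ has the required form on the cells of level $n+1$. The modification on $I_a$ changes the logarithm of the derivative by the function $\Delta_a$ given by
\begin{equation*}
\Delta_a(\iota_a(y))=\log\gamma_a'(y)+\log\iota_{\bar a}'(\gamma_a(y))-\log\iota_{\bar a}'(y).
\end{equation*}
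It vanishes at the endpoints of $I_a$, so its extension by $0$ is continuous. By Lemma~\ref{lem:distortion}, $\abs{\Delta_a\circ\iota_a}$ is bounded by the right-hand side of \eqref{eq:gamma}. For fixed $n$, this bound tends to $0$ as $a\to\infty$ in $\Z^n$. Performing the modifications one cell at a time thus gives $C^1$ diffeomorphisms whose derivatives have uniformly convergent logarithms. So $h_{n+1}$ is a $C^1$ diffeomorphism.

Each point lies in at most one cell of each level, and in at most one of the sets $\iota_a([1/2,1])$ altogether. Therefore, for $n'>n$,
\begin{equation*}
\abs{\log h_{n'}'-\log h_n'}\le C\sum_{k\ge n}\frac{k+1}{2^k}+C\sup\{2^{-m_k}:k\ge n,\ x\text{ fails the $k$-th test}\},
\end{equation*}
where $\sup\emptyset=0$. Since $x$ is a solution, the right-hand side tends to $0$. Hence $h_n$ converges to a $C^1$ diffeomorphism $h$.

For $a\in\Z^n$, the set $R_0(a)$ misses all cells of level $n+1$, so $h(R_0(a))=h_{n+1}(R_0(a))=R_1(\bar a)$. As $a\mapsto\bar a$ is a bijection of $\Z^n$, we conclude that $h(K_0(T))=K_1(T)$.
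\end{proof}

\subsection{The reduction}

\begin{theorem}\label{thm:sets}
The map $T\mapsto(K_0(T),K_1(T))$ is continuous, and the two sets lie in the same orbit of $\Diff^1([-1,1])$ if and only if $T\in\IF$.
\end{theorem}

\begin{proof}
The maps $\iota_a$ do not depend on $T$. By Lemma~\ref{lem:distortion}, if two trees have the same first $n$ tests, then the corresponding sets are at Hausdorff distance at most $2^{-n}$. This proves continuity. The equivalence follows from Lemmas~\ref{lem:tests}, \ref{lem:read1} and~\ref{lem:realize1}.
\end{proof}

\section{Manifolds of Higher Dimension}\label{sec:high}

Let $M$ have dimension $d\ge2$ and let $r\in\{1,2,\dots,\infty\}$. There is now room to close each chain into a finite necklace, and to shift it by a rotation which is tiny in every $C^k$ norm. We identify an open subset of the interior of $M$ with $\R^d$, and let $B$ be its closed unit ball.

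\subsection{Nested necklaces}
Set $\ell_0\coloneqq1$. Given $\ell_n$, choose an even integer $N_n\ge2^n\ell_n^{-n}$, and let $O_n$ be the rotation by $2\pi/N_n$ in the first two coordinates. Let $s_n(y)\coloneqq\frac18e_1+\lambda_ny$, where $\lambda_n>0$ is so small that the balls $O_n^js_n(B)$, for $j\in\Z/N_n$, are disjoint and contained in $\{\abs{y}<1/4\}$. Put $\ell_{n+1}\coloneqq\lambda_n\ell_n$.

An \emph{address of level $n$} is an element $a$ of $\prod_{i<n}\Z/N_i$. Its entries have well-defined parities. Define similarities $\iota_a$, of ratio $\ell_n$, by
\begin{equation*}
\iota_\emptyset\coloneqq\id,\qquad\iota_{a\conc j}\coloneqq\iota_aO_n^js_n.
\end{equation*}
Let $S\coloneqq\{2/5\le\abs{y}\le1\}$. We call $B_a\coloneqq\iota_a(B)$ a \emph{bead} and $S_a\coloneqq\iota_a(S)$ its \emph{shell}. All shells are pairwise disjoint.

We need three kinds of smooth diffeomorphisms supported in $B$. The constants $C_k$ below depend only on $k$, on $d$, and on two fixed bump functions.

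\emph{Twists.} Fix a smooth function $b_0$ which is $1$ on $[0,1/4]$ and $0$ on $[1/3,\infty)$. Let $\tau_n$ rotate the point $y$ by the angle $2\pi b_0(\abs{y})/N_n$ in the first two coordinates. Then $\tau_n=O_n$ on $\{\abs{y}\le1/4\}$, and $\norm{\tau_n^{\pm1}-\id}_k\le C_k/N_n$.

\emph{Pushes.} Fix a smooth function $b_1$ supported in $(2/5,3/5)$ with $b_1(1/2)=1$. Let $\kappa_\eta(y)\coloneqq y+\eta\,b_1(\abs{y})\,y/\abs{y}$. There is $\eta_*>0$ such that, for $0\le\eta\le\eta_*$, the map $\kappa_\eta$ is a diffeomorphism with $\norm{\kappa_\eta^{\pm1}-\id}_k\le C_k\eta$. It preserves $S$ and sends the sphere of radius $1/2$ to the sphere of radius $1/2+\eta$.

\emph{Markers.} Fix distinct radii $\rho_1,\rho_2,\dots\in(3/4,1)$. Choose a smooth radial vector field which is nonzero exactly at the interior points of $S$ whose norm is not one of $1/2,\rho_1,\dots,\rho_n$. Let $\psi_n$ be its flow for a positive time so short that
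\begin{equation}\label{eq:psi}
\norm{\kappa_\eta\psi_n^{\pm1}\kappa_\eta^{-1}-\id}_n\le2^{-n}\ell_n^n\qquad\text{for all }\eta\in[0,\eta_*].
\end{equation}

So far nothing depends on a tree. Let now $T\in\Tr$ have tests $(F_n,c_n,m_n)$, and set
\begin{equation}\label{eq:eta}
\eta_n\coloneqq
\begin{cases}
\eta_*2^{-m_n}\ell_n^{r-1}&\text{if }r<\infty,\\
\eta_*\ell_n^{m_n}&\text{if }r=\infty.
\end{cases}
\end{equation}
For $a$ of level $n$ and $\epsilon\in\{0,1\}$, let $P_{\epsilon,a}$ be $\kappa_{\eta_n}$ if $\epsilon c_n+\sum_{i\in F_n}a_i$ is odd, and the identity otherwise. Define $f_T$ and $g_T$ to be the identity outside the shells, and on $S_a$ let
\begin{equation*}
f_T\coloneqq\iota_aP_{0,a}\psi_nP_{0,a}^{-1}\iota_a^{-1},\qquad
g_T\coloneqq\iota_aP_{1,a}\psi_nP_{1,a}^{-1}\iota_a^{-1}.
\end{equation*}
For $k\ge1$, rescaling a displacement from $B$ to a bead of level $n$ multiplies its $C^k$ norm by at most $\ell_n^{1-k}$. By \eqref{eq:psi}, for $n\ge k$ the shells of level $n$ contribute at most $2^{-n}$ to the $C^k$ norms of $f_T^{\pm1}-\id$ and $g_T^{\pm1}-\id$. Thus $f_T,g_T\in\Diff^\infty(M)$. They depend continuously on $T$, since the contribution of each level is locally constant in $T$.

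\begin{lemma}[Realizing a Solution]\label{lem:realize2}
If the tests of $T$ have a solution, then $f_T$ and $g_T$ are conjugate by a $C^r$ diffeomorphism supported in $B$.
\end{lemma}

\begin{proof}
Let $x$ be a solution, and write $\bar a\coloneqq(a_i+x_i)_{i<n}$ for $a$ of level $n$. Then $P_{1,\bar a}P_{0,a}^{-1}$ is the identity if $x$ passes the $n$-th test, and is $\kappa_{\eta_n}^{\pm1}$ otherwise.

Let $h_0\coloneqq\id$. Suppose that $h_n$ is a smooth diffeomorphism equal to $\iota_{\bar a}\iota_a^{-1}$ on each bead $B_a$ of level $n$. Let $h_{n+1}$ be $h_n$ outside these beads, and
\begin{equation*}
h_{n+1}\coloneqq\iota_{\bar a}\,\tau_n^{x_n}\,P_{1,\bar a}P_{0,a}^{-1}\,\iota_a^{-1}\qquad\text{on }B_a.
\end{equation*}
This is a smooth diffeomorphism which has the required form on the beads of level $n+1$.

Twists and pushes have disjoint supports, so $h_{n+1}-h_n=U_n+V_n$, where $U_n$ comes from the twists and $V_n$ from the pushes. For $k\ge1$,
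\begin{equation*}
\norm{U_n}_k\le C_k\ell_n^{1-k}/N_n,\qquad\norm{V_n}_k\le C_k\ell_n^{1-k}\eta_n.
\end{equation*}
By the choice of $N_n$, the series $\sum_nU_n$ converges in every $C^k$ norm. The map $V_n$ is supported in the shells of level $n$, and is zero unless $x$ fails the $n$-th test. Only finitely many tests of each rank are failed, so \eqref{eq:eta} gives $\norm{V_n}_k\to0$ for every finite $k\le r$. Since the $V_n$ have disjoint supports, $h_n$ converges in the $C^r$ topology to a map $h$.

The same estimates apply to $h_n^{-1}$, so $h\in\Diff^r(M)$. It maps $S_a$ onto $S_{\bar a}$ by $\iota_{\bar a}P_{1,\bar a}P_{0,a}^{-1}\iota_a^{-1}$, and it preserves the complement of the shells. Hence $hf_T=g_Th$.
\end{proof}

\begin{lemma}[Reading a Solution]\label{lem:read2}
If some $h\in\Diff^r(M)$ maps $\Fix(f_T)$ onto $\Fix(g_T)$, then the tests of $T$ have a solution.
\end{lemma}

\begin{proof}
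For either of $f_T$ and $g_T$, the shells are the nondegenerate components of the closure of the set of moved points. The fixed points in a shell of level $n$ form $n+3$ concentric spheres. So $h$ maps shells onto shells of the same level.

The complement of a shell in $M$ has two components. If the level is positive, the outer one is distinguished by containing $S_\emptyset$. Thus $h$ maps each bead of level $n\ge1$ onto a bead of level $n$, and it matches the fixed spheres in their shells in order.

It follows that there is a sequence $b\in\prod_i\Z/N_i$ with $h(B_{0^n})=B_{b|n}$ for all $n\ge1$. Let $x$ be the reduction of $b$ modulo $2$. The map $\Phi_n\coloneqq\iota_{b|n}^{-1}h\,\iota_{0^n}$ preserves $B$ and each of the spheres of radii $\rho_1,\dots,\rho_n$. If $x$ fails the $n$-th test, it sends the sphere of radius $1/2$ to that of radius $1/2+\eta_n$. So the function
\begin{equation*}
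G_n(s)\coloneqq\abs{\Phi_n(se_1)}^2-s^2\qquad(0\le s\le1)
\end{equation*}
vanishes at $\rho_1,\dots,\rho_n$, and $G_n(1/2)\ge\eta_n$ whenever $x$ fails the $n$-th test.

Fix a finite $k$ with $1\le k\le r$, and expand $h$ to order $k$ at the common point of the beads $B_{0^n}$. On $B_{0^n}$ the Taylor remainder is $o(\ell_n^k)$. So, uniformly on $B$, the map $\Phi_n$ differs by $o(\ell_n^{k-1})$ from a polynomial map of degree at most $k$. Since $\abs{\Phi_n}\le1$, the function $G_n$ differs by $o(\ell_n^{k-1})$ from a polynomial of degree at most $2k$. For $n>2k$, that polynomial is $o(\ell_n^{k-1})$ at the points $\rho_1,\dots,\rho_{2k+1}$, which do not depend on $n$. By Lagrange interpolation,
\begin{equation}\label{eq:taylor}
G_n(1/2)=o(\ell_n^{k-1}).
\end{equation}

Given a rank $m$, take $k=r$ if $r$ is finite, and $k=m+1$ otherwise. By \eqref{eq:eta}, the ratio $\eta_n/\ell_n^{k-1}$ is the same positive number for all tests of rank $m$. By \eqref{eq:taylor}, $x$ fails only finitely many of them.
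\end{proof}

\subsection{The reduction}

\begin{theorem}\label{thm:high}
Let $d\ge2$ and $r\in\{1,2,\dots,\infty\}$. The maps $T\mapsto(f_T,g_T)$ and $T\mapsto(\Fix(f_T),\Fix(g_T))$ are continuous, and the following are equivalent:
\begin{enumerate}
\item $T\in\IF$;
\item $f_T$ and $g_T$ are conjugate in $\Diff^r(M)$;
\item $\Fix(f_T)$ and $\Fix(g_T)$ lie in the same orbit of $\Diff^r(M)$.
\end{enumerate}
All the maps $f_T,g_T$ lie in one topological conjugacy class.
\end{theorem}

\begin{proof}
We have seen that $f_T$ and $g_T$ are continuous in $T$. If two trees have the same first $n$ tests, the corresponding fixed point sets agree outside the beads of level $n$, and contain the boundaries of these beads. Their Hausdorff distance therefore tends to $0$ as $n\to\infty$, so the fixed point sets are continuous in $T$ as well.

By Lemmas~\ref{lem:tests} and~\ref{lem:realize2}, (1) implies (2). Clearly (2) implies (3), and (3) implies (1) by Lemmas~\ref{lem:read2} and~\ref{lem:tests}.

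Finally, let $f_*$ be equal to $\iota_a\psi_n\iota_a^{-1}$ on each shell $S_a$ of level $n$, and to the identity elsewhere. It does not depend on $T$. For $\epsilon\in\{0,1\}$, the map which is $\iota_aP_{\epsilon,a}\iota_a^{-1}$ on each $S_a$ and the identity elsewhere is a homeomorphism, because it fixes the boundaries of the shells and their diameters tend to $0$. It conjugates $f_*$ to $f_T$ if $\epsilon=0$, and to $g_T$ if $\epsilon=1$.
\end{proof}

\end{document}
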